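\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\PN}{\mathbb P_N}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\sH}{\mathscr H}
\newcommand{\sG}{\mathscr G}
\newcommand{\sD}{\mathscr D}
\newcommand{\sP}{\mathscr P}
\newcommand{\sI}{\mathscr I}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title{Large Deviation Principle for the Empirical Process of the Two-Dimensional Coulomb Gas}
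\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ Brownian particles on the two-dimensional torus with Coulomb repulsion, at inverse temperature $\beta=2$ and without mean-field rescaling. We prove the full large deviation principle at speed $N$ for the empirical process. The rate function is finite only on incompressible path measures. It is not convex, and it is expressed through the self-diffusion coefficient of the Ginibre point process. Propagation of chaos follows.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Outline}

\subsection{Introduction}

In equilibrium, a tagged particle in a reversible system converges to a Brownian motion whose variance is given by a variational formula \cite{KV,GP,O1}. A finer description of the motion of individual particles is provided by the \emph{empirical process} $R_N=\frac1N\sum_i\delta_{X_i(\cdot)}$. For symmetric simple exclusion, Quastel \cite{Q} found the hydrodynamic limit for colored particles and Rezakhanlou \cite{R} deduced the law of large numbers for $R_N$. Quastel, Rezakhanlou and Varadhan \cite{QRV} then proved the large deviation principle (LDP).

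Seo \cite{S} obtained the first such LDP for diffusions. He treated Grigorescu's Brownian motions with local interaction on the circle \cite{G} and found a rate function of the same form as in \cite{QRV}, which suggests that this form is universal. That model is a zero-range limit of particles interacting through a pair potential, and it has two simplifying features. The unlabeled particles are independent, and an explicit correction turns each trajectory into a martingale. Both features are lost for a true potential. To our knowledge, no LDP for $R_N$ has been established for Brownian particles with a pair potential acting at the scale of the interparticle distance. Results for singular mean-field interactions, such as \cite{HHMT}, concern forces of order $1/N$, which leave the diffusivity of a particle unchanged.

We prove such an LDP for the two-dimensional one-component plasma at the Ginibre temperature. The force is singular, of long range, and of order one for each pair. The system of colors is of non-gradient type, and its corrector is not explicit. The classical non-gradient method \cite{V,Q} relies on mixing and spectral gap estimates in boxes, uniformly in the boundary condition. We have no such estimates for the Coulomb interaction, and we proceed without them.

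\subsection{Brownian Particles with Coulomb Interaction}

\subsubsection{Definition of the particle system}
Let $\T=\R^2/\mathbb Z^2$, and let $G$ be the mean-zero solution of $-\Delta G=2\pi(\delta_0-1)$. Thus $G(x)\sim-\log|x|$ near $0$. We consider
\begin{equation}\label{sde}
dX_i=-\sum_{j\ne i}\nabla G(X_i-X_j)\,dt+dB_i,\qquad 1\le i\le N,\quad 0\le t\le T,
\end{equation}
where the $B_i$ are independent planar Brownian motions. The energy is a Lyapunov function, so the particles never collide. The process is reversible with respect to
\[
\mu_N(dx)=Z_N^{-1}\exp\Big\{-2\sum_{i<j}G(x_i-x_j)\Big\}dx .
\]
Since the logarithm is scale invariant, \eqref{sde} is the diffusive rescaling of a gas of unit density on a torus of side $\sqrt N$. We write $\PN$ for the law of the process with initial distribution $\nu_N$.

\medskip\noindent\textbf{Assumption 1.} \emph{There is a constant $C$ such that $\|d\nu_N/d\mu_N\|_{L^2(\mu_N)}\le e^{CN}$.}
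\medskip

For example, $\nu_N$ may be $\mu_N$ conditioned on any event of probability at least $e^{-CN}$.

\subsubsection{Self-diffusion coefficient}
Let $\bP$ be the Ginibre process of intensity one, that is, the determinantal process on $\mathbb C=\R^2$ with kernel $\exp\{\pi(z\bar w-|z|^2/2-|w|^2/2)\}$. Let $\bP^0$ be its Palm measure, with a point at the origin. A function $u(a)$ of a configuration $\omega$ and a point $a\in\omega$ is \emph{covariant} if it depends only on $\omega-a$. We write $\nabla_b$ for the gradient in the position of $b\in\omega$ with the other points fixed; $b=a$ is allowed.

Let $\sH$ be the Hilbert space of covariant fields $\eta(a)=(\eta_b(a))_{b\in\omega}$ with values in $\R^2$ and norm $\|\eta\|^2=\bE^0\sum_b|\eta_b(0)|^2$. Let $\sD$ consist of the smooth covariant functions with bounded derivatives that, for some $r$ and $n$, depend only on $\omega\cap B(a,r)$ and vanish when this ball contains more than $n$ points. Let $\sG$ be the closure of $\nabla\sD$ in $\sH$. For $e\in\R^2$ put $\mathbf e_b(a)=e\one_{b=a}$. The self-diffusion coefficient is given by the usual formula
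\begin{equation}\label{S}
S|e|^2=\inf_{\chi\in\sD}\|\mathbf e+\nabla\chi\|^2 .
\end{equation}
It is a scalar by rotation invariance. We denote by $\eta^e$ the projection of $\mathbf e$ on $\sG^\perp$, so that $\langle\eta^e,\mathbf e'\rangle=S\,e\cdot e'$.

\subsubsection{Empirical density of colors}
Fix a smooth radial probability density $\iota$, supported in the unit disc and positive on the disc of radius $1/2$. Put $\iota_r=r^{-2}\iota(\cdot/r)$. If particle $i$ has color $\sigma_i\in\{1,\dots,m\}$, the smoothed density of color $c$ is
\[
\theta^\eps_c(x)=\frac1N\sum_{i:\sigma_i=c}\iota_\eps(x-x_i).
\]
Let $\mathsf P$ be the orthogonal projection of $L^2(\T;\R^2)$ onto divergence-free fields. For densities $\theta=(\theta_c)$ and vector fields $h=(h_c)$, put $\bar h=\sum_c\theta_ch_c$ and
\begin{equation}\label{q}
q_\theta(h,h')=\int_\T\Big[S\Big(\sum_c\theta_c\,h_c\cdot h'_c-\bar h\cdot\bar h'\Big)+\mathsf P\bar h\cdot\mathsf P\bar h'\Big]dx .
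\end{equation}
This form will turn out to be the mobility of the colors.

\subsection{Main Results}
A probability measure $Q$ on $C([0,T],\T)$ is \emph{incompressible} if all its one-time marginals are Lebesgue measure. Let $W_S$ be the incompressible law of Brownian motion with covariance $St\,\mathrm{Id}$. By Girsanov theory \cite{Fol}, an incompressible $Q$ has finite relative entropy $H(Q|W_S)$ if and only if, under $Q$,
\[
dX_t=\beta_t\,dt+\sqrt S\,dB_t,\qquad \beta\text{ predictable},\quad E^Q\!\int_0^T|\beta_t|^2dt<\infty .
\]
In that case $H(Q|W_S)=\frac1{2S}E^Q\int|\beta_t|^2dt$. The mean velocity $v(t,x)=E^Q[\beta_t\,|\,X_t=x]$ is divergence free, and we define
\begin{equation}\label{rate}
\sI(Q)=\frac12\int_0^T\!\!\int_\T|v|^2\,dx\,dt+\frac1{2S}E^Q\!\int_0^T|\beta_t-v(t,X_t)|^2dt
=H(Q|W_S)-\frac{1-S}{2S}\int_0^T\!\!\int_\T|v|^2\,dx\,dt .
\end{equation}
For all other $Q$ we set $\sI(Q)=\infty$.

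\begin{thm}\label{main}
We have $\frac12\le S<1$. Under Assumption 1, $R_N$ satisfies the LDP in the weak topology, with speed $N$ and good rate function $\sI$. That is, for every Borel set $A$ of probability measures on $C([0,T],\T)$,
\[
-\inf_{A^\circ}\sI\le\liminf_{N\to\infty}\frac1N\log\PN[R_N\in A]\le\limsup_{N\to\infty}\frac1N\log\PN[R_N\in A]\le-\inf_{\bar A}\sI .
\]
\end{thm}

The only zero of $\sI$ is $W_S$, which gives propagation of chaos.

\begin{cor}
Under Assumption 1, $R_N\to W_S$ in probability, exponentially fast. If $\nu_N$ is exchangeable, then $(X_1,\dots,X_k)$ converges in law to $W_S^{\otimes k}$ for each $k$.
\end{cor}

\begin{rem}
The first expression in \eqref{rate} has the structure found in \cite{QRV,S}. One term is the cost of the collective flow. The other is the entropy relative to the motion of a tagged particle in that flow. If $S$ were $1$, then $\sI$ would be the convex functional of the Brenier--Schr\"odinger problem \cite{ACLZ}. Since $S<1$, it is not convex. The laws with constant drifts $e$ and $-e$ each cost $T|e|^2/2$, while their equal mixture costs at least $T|e|^2/(2S)-\log2$.
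\end{rem}

\begin{rem}
The bound $S\ge\frac12$ conflicts with \cite{O3}, where the self-diffusion matrix of the infinite Ginibre dynamics is stated to vanish. We use nothing from that paper, and we have not located the source of the discrepancy. The proof of the bound (Proposition \ref{bounds}) is short and does not use the large deviation analysis.
\end{rem}

Section 2 states the replacement lemma and proves local equilibrium. The idea is that a density with the relevant amount of Fisher information corresponds to a fermionic state with a \emph{bounded} number of particles outside the lowest Landau level. The link between Ginibre statistics and the $\bar\partial$-estimate was recently used to prove Poincar\'e inequalities \cite{Su,Ch,BL}, and we borrow it from there. Section 3 characterizes the closed forms seen by a tagged particle. Section 4 proves the replacement lemma, and Section 5 proves Theorem \ref{main}, using colors to record the past of each particle as in \cite{QRV}. The determinantal structure is essential in Section 2, and we make no claim for other temperatures.

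\section{Super-exponential Estimates}

\subsection{Replacement Lemma}
Fix $0\le t_1<t_2\le T$. A \emph{control} is a family $h=(h_c(t,x))_{c\le m}$ of vector fields, measurable in $t$, with $\int\|h(t)\|_{C^k}^2dt<\infty$ for every $k$. For smooth functions $g=(g_c(t,x))$ put
\[
\mathsf L_N(g)=\frac1N\sum_i\Big[g_{\sigma_i}(t_2,X_i(t_2))-g_{\sigma_i}(t_1,X_i(t_1))-\int_{t_1}^{t_2}\Big(\partial_t+\frac S2\Delta\Big)g_{\sigma_i}(t,X_i(t))\,dt\Big].
\]
The coloring may be random, provided that it is determined at time $t_1$, possibly with the help of independent randomness.

\begin{thm}[Replacement Lemma]\label{repl}
Given a countable family of controls, there are vector fields $b[h]=b_{N,\sigma}[h](t,\cdot)$ on $\T^N$, with $\int\|b[h](t)\|_\infty^2dt<\infty$, such that for all $h,h',\nabla g$ in the family and all $\delta>0$,
\begin{align}
&\lim_{N\to\infty}\frac1N\log\PN\Big[\Big|\frac1N\int_{t_1}^{t_2}b[\nabla g]\cdot dB-\mathsf L_N(g)\Big|>\delta\Big]=-\infty,\label{r1}\\
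&\lim_{\eps\to0}\limsup_{N\to\infty}\frac1N\log\PN\Big[\int_{t_1}^{t_2}\Big|\frac1N\,b[h]\cdot b[h']-q_{\theta^\eps}(h,h')\Big|dt>\delta\Big]=-\infty .\label{r2}
\end{align}
Here $\eps$ runs through the numbers $1/k$.
\end{thm}

\subsection{Preliminary Estimates}
Until the end of Section 4.1 we multiply all lengths by $\sqrt N$. The configuration $\omega=\{\sqrt Nx_i\}$ lies in a torus of area $N$. For a point $a$ of that torus, $\tilde a=a/\sqrt N\in\T$ is its macroscopic position. We put $G_N(a)=G(\tilde a)$.

Let $\mu$ be the law of the colored configuration under $\mu_N$. Given $\omega$, the coloring is uniform among those with prescribed numbers of each color. For a smooth positive probability density $f$ with respect to $\mu$, let
\[
I(f)=\int\frac{|\nabla f|^2}{f}\,d\mu,\qquad \bar f=E_\mu[f\,|\,\omega].
\]
By convexity $I(\bar f)\le I(f)$. Let $\sP_K$ be the set of all such $f$ with $I(f)\le K$, with arbitrary numbers of each color. A statement holds \emph{uniformly in probability} if it holds in $P_f$-probability uniformly over $f\in\sP_K$, for each $K$.

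\subsubsection{Determinantal structure}
The holomorphic line bundles of degree $N$ on the torus are parametrized by $\alpha\in\T$. Give them the metric with local weight $e^{-\pi|z|^2}$. Let $\Pi$ be the projection onto the $N$-dimensional space of holomorphic sections, the lowest Landau level. Let $\Psi_\alpha$ be the normalized Slater determinant of an orthonormal basis of this space. Then $\mu^\alpha=|\Psi_\alpha|^2dx$ is determinantal with kernel $\Pi$. We use three classical facts.

First, as a function of one variable, $\Psi_\alpha$ vanishes at the other particles and at one more point, which is fixed by Abel's theorem. Comparing the Laplacians of the logarithms gives $\mu^\alpha=\text{const}\cdot e^{-2G(\sum x_i-\alpha)}\mu_N$; see \cite{Fo}. The constant does not depend on $\alpha$, by translation. Hence $\mu_N=\int\mu^\alpha d\alpha$.

Second, the kernel of $\Pi$ is a periodization of the Ginibre kernel. Thus $\Pi(z,z)=1+O(e^{-cN})$, and $\mu^\alpha$ converges locally in total variation to $\bP$, uniformly in $\alpha$ and in the base point.

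Third, multiply the weight by $e^\xi$, where $|\Delta\xi|\le2\pi$, and let $\Pi_\xi$ be the corresponding projection. H\"ormander's estimate \cite{H} and the sub-mean value inequality give
\begin{equation}\label{hor}
\|\Pi_\xi^\perp s\|^2\le\tfrac2\pi\|\bar\partial s\|^2,\qquad \Pi_\xi(z,z)\le C .
\end{equation}
Applying \eqref{hor} to $\zeta$ times each element of an orthonormal basis, we get, for every smooth function $\zeta$,
\begin{equation}\label{HS}
\|\Pi_\xi^\perp\zeta\,\Pi_\xi\|_{HS}^2\le C\|\nabla\zeta\|_2^2 .
\end{equation}

Write $Y_\xi=\sum_{a\in\omega}\xi(a)-\int\xi$. The next bound is a simple case of the sub-Gaussian inequalities studied in \cite{Be}.

\begin{lem}\label{expm}
If $|\Delta\xi|\le2\pi$, then $\log E_{\mu^\alpha}e^{Y_\xi}\le C(1+\|\nabla\xi\|_2^2)$.
\end{lem}
\begin{proof}
The measure tilted by $e^{tY_\xi}$ is determinantal with kernel $\Pi_{t\xi}$. The second derivative of $\log Ee^{tY_\xi}$ is the variance of $Y_\xi$ under this measure, namely $\|\Pi_{t\xi}^\perp\xi\Pi_{t\xi}\|_{HS}^2$. Apply \eqref{HS}. The first derivative at $0$ is $O(e^{-cN})\|\nabla\xi\|_2$.
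\end{proof}

For $r\ge1$ define the smoothed electric field $\cE_r(z)=\sum_a\nabla(G_N*\iota_r)(z-a)$, and put $\cE=\cE_1$. The kernel $k_r=\nabla(G_N-G_N*\iota_r)$ is supported in $B(0,r)$ and does not depend on $N$ for large $N$. The logarithmic gradient of $\mu$ at the point $a$ is
\begin{equation}\label{force}
F(a)=-2\cE_r(a)-2\sum_{b\ne a}k_r(a-b).
\end{equation}
Each component of $r\cE_r(z)$ is a linear statistic $Y_\xi$ with $\|\xi\|_\infty$, $\|\nabla\xi\|_2$ and $\|\Delta\xi\|_\infty$ bounded. The same is true of its derivatives. By Lemma \ref{expm} and Sobolev embedding,
\begin{equation}\label{field}
\Big\|\sup_{B(z,1)}|\cE_r|\Big\|_{L^p(\mu^\alpha)}\le C_p/r .
\end{equation}
The differences $\cE_r-\cE_{r'}$ are local functions of $\omega$. Letting $r'\to\infty$ therefore defines $\cE_r$ and $F$ under $\bP$, with \eqref{force} and \eqref{field} still valid. Moreover $(\omega,\cE)$ converges locally in law as $N\to\infty$.

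\subsubsection{Estimates based on the Dirichlet form}
For a set $A$ of unlabeled configurations, let $A^M$ be the set of configurations that differ from some member of $A$ in at most $M$ points.

\begin{lem}\label{few}
For $f\in\sP_K$ and $M\ge1$, there is a measure $P'$ on unlabeled configurations, of mass at most one, such that $P_f(A)\le2P'(A)+K/M$ for all $A$, and
\begin{enumerate}
\item[(a)] $P'(A)\le N^{C_M}\sup_\alpha\mu^\alpha(A^M)$;
\item[(b)] $E'|Y_\xi|^{2p}\le C_{M,p}\,(\|\xi\|_\infty^2+\|\nabla\xi\|_2^2)^p$ for all integers $p\geq 1$.
\end{enumerate}
\end{lem}
\begin{proof}
The wave function $\varphi=\sqrt{\bar f}\,\Psi_\alpha$ is antisymmetric, and $\int\|\varphi\|^2d\alpha=1$. Let $\mathcal N=\sum_i\Pi_i^\perp$ count the excited particles. Since $\bar\partial_i\varphi=(\bar\partial_i\sqrt{\bar f})\Psi_\alpha$, \eqref{hor} gives
\[
\int\langle\varphi,\mathcal N\varphi\rangle\,d\alpha\le\frac{I(\bar f)}{8\pi}.
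\]
Put $\varphi'=\one_{\mathcal N\le M}\varphi$ and $P'(A)=\int\|\one_A\varphi'\|^2d\alpha$. The first claim follows from Markov's inequality.

For (a), write $\varphi'=\sum_{|J|\le M}\varphi_J$, where $\varphi_J=\prod_{i\in J}\Pi_i^\perp\prod_{i\notin J}\Pi_i\,\varphi$. For fixed $x_J$, the function $\varphi_J(x_J,\cdot)$ is a combination of Slater determinants of $N-|J|$ holomorphic sections. By the Cauchy--Schwarz inequality and the Cauchy--Binet formula,
\[
|\varphi_J(x)|^2\le\|\varphi_J(x_J,\cdot)\|^2\binom N{|J|}\,\rho(x_{J^c}),
\]
where $\rho$ is the marginal density of $\mu^\alpha$. Hence $\|\one_A\varphi_J\|^2\le N^M\mu^\alpha(A^M)\|\varphi\|^2$. Summing over $J$ gives (a).

For (b) we use standard bounds in second quantization; see \cite{BPS}. We may take $\xi$ real. A state with $\mathcal N=n$ has $n$ excited particles and $n$ holes. Split $\xi$ into four blocks with respect to $\Pi$. After subtracting $\operatorname{Tr}\Pi\xi$, the two diagonal blocks act only on the excited particles and on the holes, each with norm at most $n\|\xi\|_\infty$. The off-diagonal blocks create or remove one particle--hole pair, with norm at most $\sqrt{n+1}\,\|\Pi^\perp\xi\Pi\|_{HS}$. So $Y_\xi$ maps $\{\mathcal N\le n\}$ into $\{\mathcal N\le n+1\}$, and by \eqref{HS} its norm there is at most $C_n(\|\xi\|_\infty+\|\nabla\xi\|_2)$. Iterate $p$ times.
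\end{proof}

Let $\mathcal Q$ be the class of bounded covariant functions of the restriction of $(\omega,\cE)$ to a ball around $a$ that are continuous $\bP^0$-almost everywhere. The topology is vague convergence for $\omega$ and uniform convergence for $\cE$. We use the same name for functions of finitely many nearby points. Let $n(z)$ be the number of points in $B(z,1)$.

\begin{lem}[Local equilibrium]\label{loceq}
The average $\frac1N\int n(z)^4dz$ is bounded uniformly in probability. For $g\in\mathcal Q$,
\[
\frac1N\sum_{a\in\omega}\psi(\tilde a)g(a)\longrightarrow\bE^0[g]\int_\T\psi
\]
uniformly in probability, and uniformly over $\psi$ in compact subsets of $C(\T)$.
\end{lem}
\begin{proof}
The first claim follows from Lemma \ref{few}(b). Let $g_0$ be a bounded local function of $\omega$. The integral $V=\int\psi(\tilde z)g_0(\omega-z)\,dz$ changes by a bounded amount when one point is added or removed. By \cite[Theorem 3.5]{PP}, a $1$-Lipschitz functional of a determinantal process with $N$ points deviates from its mean by $t$ or more with probability at most $5\exp\{-t^2/(16(t+2N))\}$. Hence $V/N$ concentrates exponentially under $\mu^\alpha$ at $\bE[g_0]\int\psi$. By Lemma \ref{few}(a) it converges uniformly in probability.

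By Lemma \ref{few}(b), $E'\sup_{B(z,1)}|\cE_r|^2\le C_M/r^2$, while $\cE-\cE_r$ is local. So the convergence extends to continuous functions of $(\omega,\cE)$, and then to almost everywhere continuous ones. Finally take $g_0=\sum_a\iota(a)g(a)$, truncated with the help of the first claim.
\end{proof}

\begin{lem}\label{stress}
Let $v$ be a smooth divergence-free field on $\T$, and let $A_v=\sqrt N\sum_av(\tilde a)\cdot F(a)$. Then $\sup_{\sP_K}E_f|A_v|$ is at most $C_K\|v\|_{C^2}N$, and it is $o(N)$.
\end{lem}
\begin{proof}
In macroscopic variables, $A_v=-\sum_{i\ne j}(v(x_i)-v(x_j))\cdot\nabla G(x_i-x_j)$. We first show that $A_v/N\to0$ uniformly in probability. Split the force as in \eqref{force}.

In the part with kernel $k_r$, a Taylor expansion gives bounded local summands that are linear in $\nabla v(\tilde a)$. By Lemma \ref{loceq} this part is $o(N)$, because $\int\nabla v=0$.

For the other part put $\rho_k=\sum_je^{2\pi ik\cdot x_j}$ and $w(k)=k|k|^{-2}\hat\iota(rk/\sqrt N)$, with $w(0)=0$. After symmetrization this part is a constant multiple of
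\[
\sum_{k,l\in\mathbb Z^2}\hat v(l)\cdot\big(w(k)-w(k+l)\big)\,\rho_{k+l}\,\rho_{-k}.
\]
The terms containing $\rho_0$ vanish because $\hat v(l)\cdot l=0$. We have
\[
|w(k)-w(k+l)|\le C(1+|l|)^C(1+|k|)^{-2}(1+r|k|/\sqrt N)^{-4},
\]
and Lemma \ref{few}(b) gives $E'|\rho_k|^2\le C_M|k|^2$ for $k\ne0$. So the $E'$-mean of the modulus of this part is at most $C_{M,v}N/r^2$. Let $N$, $r$ and $M$ tend to infinity, in this order.

It remains to prove uniform integrability. Normalize $\|v\|_{C^2}=1$. Let $\zeta$ be smooth, odd and nondecreasing, with $\zeta=0$ on $[0,\delta]$ and $\zeta=1$ on $[2\delta,\infty)$. The function $A_v$ is the $\mu$-divergence of the field $(v(x_i))_i$. The derivative of $A_v$ along this field is a sum of $N(N-1)$ bounded terms. With $\pi_\delta=P_f(|A_v|>\delta N)$, integration by parts gives
\[
E_f|A_v|\le2\delta N+E_f[A_v\,\zeta(A_v/N)]\le2\delta N+N\sqrt{K\pi_\delta}+C\delta^{-1}N\pi_\delta .
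\]
Both claims follow.
\end{proof}

\subsection{Exchange of Colors}
Let $\tau_{ab}$ exchange the colors at $a,b\in\omega$, and put
\[
d(a,b)^2=E_\mu\big[(\sqrt f-\sqrt f\circ\tau_{ab})^2\,\big|\,\omega\big].
\]
Then $E_\mu[\,|f-f\circ\tau_{ab}|\,|\,\omega]\le2\sqrt{\bar f}\,d(a,b)$. For $R\ge4$, call the pair $(a,b)$ \emph{$(R,\Lambda)$-regular} if $|a-b|\le R$, the points in $B(a,3R)$ are $1/\Lambda$-separated, and $\int_{B(a,3R)}|\cE|\le\Lambda$. Let $s_a$ be the indicator that $a$ has a given color.

\begin{lem}\label{swap}
We have $E_\mu\sum_{(a,b)\text{ regular}}d(a,b)^2\le C_{R,\Lambda}I(f)$. Consequently, if $g(a,b)$ is a function of $\omega$ supported on regular pairs, then
\begin{equation}\label{swapb}
\Big|E_f\sum_{a,b}(s_a-s_b)g(a,b)\Big|\le C_{R,\Lambda}\,I(f)^{1/2}\Big(E_f\sum_{a,b}g(a,b)^2\Big)^{1/2}.
\end{equation}
\end{lem}
\begin{proof}
Fix two labeled particles and a point $z$ of a unit grid, and freeze all the other particles. Suppose that some position of the two particles is regular, with the first within distance $1$ of $z$. Then the frozen points in $B(z,3R-1)$ are separated, and hence bounded in number. The remaining frozen points and the background create a field that is harmonic in this ball. By the bound on $\int|\cE|$ and the mean value property, that field is bounded on $B(z,2R)$.

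Consider the positions of the two particles in $B(z,2R)$ that are at distance at least $1/(10\Lambda)$ from each other and from the frozen points. On this set the conditional density is bounded above and below by fixed multiples of one constant. Each regular position is joined to the exchanged position, inside this set, by a chain of boundedly many overlapping balls of fixed radius. Apply the Poincar\'e inequality to $\sqrt f$ on each ball. Then integrate over the frozen points, and sum over $z$ and the two labels. Each particle has boundedly many partners, so the first claim follows. The second follows from the Cauchy--Schwarz inequality.
\end{proof}

Regular pairs need not connect the whole configuration, so we use a percolation argument. Take a square grid of large mesh $\ell$. On the torus we adjust $\ell$ by $o(1)$ so that the grid fits. A site $z$ is \emph{good} if $B(z,\ell/2)$ contains a point, the points in $B(z,7\ell)$ are $\ell^{-3}$-separated, and $\int_{B(z,7\ell)}|\cE|\le\ell^3$. Otherwise it is \emph{bad}. For good $z$, let $p(z)$ be the point of $\omega$ nearest to $z$. If $z$ and $z'$ are good neighbors, then $(p(z),p(z'))$ is $(2\ell,\ell^3)$-regular. So is $(a,p(z))$ for every $a$ in the cell of $z$. A \emph{cluster} $\cC$ is a component of the set of bad sites, with diagonal neighbors counted as adjacent.

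\begin{lem}\label{perc}
There are numbers $\delta_\ell\to0$ such that $\bP(\text{all sites of }Z\text{ are bad})\le\delta_\ell^{|Z|}$ for every finite $Z$. On the torus, let $\Omega_N$ be the event that no cluster has more than $\log^3N$ sites and
\begin{equation}\label{clu}
\sum_{|\cC|>D}|\cC|^8\le C\delta_\ell\,2^{-D}N\ell^{-2}+\sqrt N\qquad\text{for all }D\ge0 .
\end{equation}
If $\ell$ is large, then $P_f(\Omega_N)\to1$ uniformly on $\sP_K$.
\end{lem}
\begin{proof}
Call a site \emph{suspect} if it is bad when the bound $\ell^3$ on the field is replaced by $\ell^3/2$. We estimate the $\mu^\alpha$-probability that all sites of $Z$ are suspect for the same reason.

For empty balls the probability is a Fredholm determinant, which is at most $e^{-c\ell^2|Z|}$. For close pairs, pass to a fixed proportion of $Z$ with disjoint balls. Hadamard's inequality then gives the bound $(C\ell^{-4})^{c|Z|}$.

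For the field, choose points $y_z\in B(z,7\ell)$ and vectors $e_z$ whose length is a small constant. Then $\sum_ze_z\cdot\cE(y_z)=Y_\xi$ with $|\Delta\xi|\le2\pi$ and $\|\nabla\xi\|_2^2\le C|Z|$. By Lemma \ref{expm}, $E\exp\{c\sum_z|\cE(y_z)|\}\le C^{|Z|}$. Averaging over the $y_z$ with Jensen's inequality gives the bound $(Ce^{-c\ell})^{|Z|}$.

So all sites of $Z$ are suspect with probability at most $\delta_\ell^{|Z|}$, and this bound passes to $\bP$. The probability of finding $n$ disjoint connected sets of $k$ suspect sites is at most $(eN\ell^{-2}(C\delta_\ell)^k/n)^n$. Hence, outside an event of probability smaller than any power of $N$, no connected suspect set has $\log^2N$ sites, and $n\le e^2N\ell^{-2}(C\delta_\ell)^k+\log^2N$ for every $k$.

Moving one point changes $\cE$ by at most $C/(1+\text{distance})$, the distance being to its old or new position. So if $M$ points are moved, all but $C_M$ of the bad sites remain suspect. Therefore $\mu^\alpha((\Omega_N^c)^M)$ is smaller than any power of $N$, and Lemma \ref{few}(a) applies.
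\end{proof}

We now reroute the grid around the clusters, on $\Omega_N$ and almost surely under $\bP$. \emph{Fill} each cluster by adding the sites that it encloses. Every site lies in at most one maximal filled cluster. The outer boundary of a cluster consists of good sites and is connected by grid edges \cite{T}. Put $z^*=z$ if $z$ lies in no filled cluster. Otherwise let $z^*$ be the lexicographically first site on the outer boundary of the maximal filled cluster containing $z$.

For each edge $zz'$ choose, by a translation invariant rule, a path $\Gamma(zz')$ of good sites from $z^*$ to $z'^*$. It is the edge itself if neither endpoint lies in a filled cluster, and it runs along the outer boundary otherwise. Let $W(\mathfrak e)$ be the number of paths through the edge $\mathfrak e$. It is at most $1$ plus a constant times the total size of the adjacent clusters. Thus $\sum W^2\le CN$ on $\Omega_N$, and $\bE W^2<\infty$.

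Let $\theta^\eps$ be the smoothed density of the color indicated by $s$, and put $\hat s_a=s_a-\theta^\eps(\tilde a)$. We write $V\approx0$ if $\lim_{\eps\to0}\limsup_N\sup_{\sP_K}E_f|V|=0$ for every $K$.

\begin{lem}[Mixing of colors]\label{color}\hfill
\begin{enumerate}
\item[(a)] Let $g(a)$ be a function of $\omega$ and a Lipschitz function of the profiles $\theta_c^\eps$. If $\limsup_N\sup_{\sP_K}\frac1NE_f\sum g(a)^2$ is bounded in $\eps$, then $\frac1N\sum\hat s_ag(a)\approx0$.
\item[(b)] Let $g(a,b)$ be a bounded function of $\omega$, with boundedly many nonzero entries in each row and column. Then $\frac1N\sum_{a\ne b}\hat s_a\hat s'_b\,g(a,b)\approx0$ for any two color indicators $s,s'$.
\item[(c)] $\lim_{\eps,\eps'\to0}\limsup_N\sup_{\sP_K}E_f\int|\theta^\eps-\theta^{\eps'}|=0$.
\end{enumerate}
\end{lem}
\begin{proof}
For fixed $\eps$, Lemma \ref{loceq} shows that $\sum_c\theta^\eps_c\to1$ in the supremum norm, uniformly in probability. We claim that
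\begin{equation}\label{mp}
\lim_{\eps\to0}\limsup_{N\to\infty}\sup_{\sP_K}\frac1{N^2}E_\mu\sum_{a,b}\iota_\eps(\tilde a-\tilde b)\,|f-f\circ\tau_{ab}|=0 .
\end{equation}
We may work on $\Omega_N$. By \eqref{clu} and the moment bound in Lemma \ref{loceq}, the cells of filled clusters contain a fraction of the particles that tends to $0$ as $\ell\to\infty$. We discard these particles.

For the other pairs $(a,b)$, join their cells by a horizontal segment followed by a vertical one, and replace each edge by its path $\Gamma$. After erasing loops, $\tau_{ab}$ is a product of the transpositions along the path, each used at most twice. Transpositions preserve $\mu(\cdot|\omega)$. So $d(a,b)$ is at most twice the sum of $d$ along the path.

A given edge lies on the original two segments for at most $C_\ell(\eps\sqrt N)^3$ pairs. Hence these pairs contribute to \eqref{mp} at most
\[
C_\ell\,\eps N^{-1/2}E_\mu\Big[\sqrt{\bar f}\,\one_{\Omega_N}\sum_{\mathfrak e}W(\mathfrak e)\,d(\mathfrak e)\Big]+o(1)\le C_\ell\,\eps\sqrt K+o(1).
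\]
Here the $o(1)$ accounts for the first and last steps, and we used Lemma \ref{swap}. Letting $\eps\to0$ and then $\ell\to\infty$ proves \eqref{mp}.

Now let $|G_a|\le1$ be functions of the colored configuration with $N^{-2}E_f\sum_{a,b}|G_a\circ\tau_{ab}-G_a|\to0$. Up to a vanishing error, $\hat s_a=\frac1N\sum_b\iota_\eps(\tilde a-\tilde b)(s_a-s_b)$. Changing variables by $\tau_{ab}$ bounds $|\frac1NE_f\sum_a\hat s_aG_a|$ by the expression in \eqref{mp}, plus $o(1)$.

Let $\zeta$ be a Lipschitz approximation of the sign function, and let $V$ be the average to be estimated. For (a), take $G_a$ to be a truncation of $g(a)$ times $\zeta(V)$, truncating $g$ in $V$ as well. For (b), take a multiple of $\zeta(V)\sum_{b\ne a}\hat s'_bg(a,b)$. These choices are admissible because an exchange of colors changes $\theta^\eps$ and $V$ by $O_\eps(1/N)$.

For (c), work at scale $\eps'$ and take $G_a=\int\iota_\eps(x-\tilde a)\,\zeta(\theta^\eps-\iota_\eps*\theta^{\eps'})(x)\,dx$. This shows that $\theta^\eps-\iota_\eps*\theta^{\eps'}$ is small in $L^1$ when $\eps'$ is small, uniformly in $\eps$. Now exchange $\eps$ and $\eps'$, noting that $\iota_\eps*\theta^{\eps'}=\iota_{\eps'}*\theta^\eps$.
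\end{proof}

\section{Self-Diffusion}

In this section we work under $\bP$. Let $B$ be a disc. Given the configuration outside $B$ and the number of points inside, these points have a smooth density. It is positive off the diagonals, and its logarithmic gradient is $(F(b))_{b\in B}$ \cite{O2,BQ}.

A \emph{test field} in $B$ is a family $\Phi=(\Phi_b)_{b\in\omega\cap B}$ of the form $\Phi^0g^0$, supported on configurations with a given number $n$ of points in $B$. The factor $\Phi^0$ is a smooth function of these points, some of which may be marked, with compact support in $B^n$ off the diagonals. The factor $g^0$ is a bounded continuous function of the outside points and of the field they create, both restricted to a larger disc. It vanishes unless those points are separated, and that field is bounded, by fixed constants. Put
\[
\dv_\mu\Phi=\sum_b\big(\nabla_b\cdot\Phi_b+F(b)\cdot\Phi_b\big).
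\]
We say that $u$ has \emph{weak gradient} $\eta$ if $\bE[u\dv_\mu\Phi]=-\bE[\eta\cdot\Phi]$ for all test fields, marked points being summed over. Equivalently, for almost every outside configuration, $u$ is a locally Sobolev function of the inside points off the diagonals. In particular the product and chain rules hold.

Under $\bP^0$ the other points are determinantal with intensity $1-e^{-\pi|z|^2}$. With \eqref{force} and \eqref{field} this gives
\begin{equation}\label{mom}
\bE^0|F(0)|^3<\infty,\qquad \bE^0|\cE_r(0)|^3\le Cr^{-3}.
\end{equation}

\subsection{Bounds on the Coefficient}

\begin{prop}\label{bounds}
We have $\frac12\le S<1$.
\end{prop}
\begin{proof}
Let $\chi\in\sD$ and $A^2=\bE^0\sum_{b\ne0}|\nabla_b\chi|^2$. We first prove
\begin{equation}\label{poin}
\operatorname{Var}_{\bP^0}\chi\le A^2/(2\pi),
\end{equation}
by adapting the argument of \cite{Su,Ch} to the Palm measure.

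Consider the spherical ensemble of $n$ points with weight $e^{-\phi}=(1+\pi|z|^2/n)^{-n-1}$, conditioned to have a point at $0$. It converges locally in total variation to $\bP^0$. Its density is proportional to $|\Psi|^2\prod_j e^{-\phi(z_j)}$, where $\Psi=\prod_{i<j}(z_i-z_j)\prod_jz_j$ in $n-1$ variables. Subtract from $\chi$ its mean, and project $\chi\Psi$ onto the holomorphic functions.

The projection is an antisymmetric polynomial of degree less than $n$ in each variable. So it equals $g\Psi$, where $g$ is a linear combination of the ratios $e_k/e_{n-1}$ of elementary symmetric polynomials. The constant term vanishes because $\chi$ is centered, and the other terms are homogeneous of negative degree. By rotation invariance, $g\perp\bar g$. As $\chi$ is real, $\langle\chi,g\rangle=\langle\chi,\bar g\rangle=\|g\|^2$. Bessel's inequality gives $\|\chi\|^2\ge2\|g\|^2$, that is, $\|\chi\|^2\le2\|\chi-g\|^2$.

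H\"ormander's estimate in each variable gives
\[
\|\chi-g\|^2\le E\sum_j|\bar\partial_j\chi|^2/\partial\bar\partial\phi(z_j).
\]
Since $\partial\bar\partial\phi\to\pi$ locally uniformly and $|\bar\partial\chi|^2=|\nabla\chi|^2/4$, we obtain \eqref{poin}.

Integration by parts gives $\bE^0\nabla_0\chi=-\bE^0[\chi F(0)]$ and $\bE^0F(0)=0$. Apply the same identity to the local part $F+2\cE_r$ of the force. Since $\dv k_r=2\pi\iota_r$ away from $0$,
\[
\bE^0\big[F(0)\cdot(F(0)+2\cE_r(0))\big]=4\pi\,\bE^0\sum_{b\ne0}\iota_r(b).
\]
Letting $r\to\infty$ gives $\bE^0|F(0)|^2=4\pi$. Thus $\bE^0(e\cdot F(0))^2=2\pi$ for a unit vector $e$. By \eqref{poin}, $|e\cdot\bE^0\nabla_0\chi|\le A$, and so
\[
\|\mathbf e+\nabla\chi\|^2\ge(1-A)_+^2+A^2\ge\tfrac12 .
\]
Finally, the Palm intensity is not constant. So a cutoff of a suitable $\chi=\sum_{b\ne0}\xi(b)$ has $\langle\mathbf e,\nabla\chi\rangle\ne0$, whence $S<1$.
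\end{proof}

\subsection{Approximation by Local Functions}
Conditional expectations do not commute with gradients, because each particle feels all the others. We control the commutator by averaging over the radius. For related uniqueness results on Dirichlet forms, see \cite{KOT}.

\begin{prop}\label{HW}
If a bounded covariant function $u$ has a weak gradient in $\sH$, then $\nabla u\in\sG$.
\end{prop}
\begin{proof}
The space $\sG$ is weakly closed. So it suffices to approximate $u$ in $L^2(\bP^0)$ by elements of $\sD$ whose gradients are bounded in $\sH$. After multiplying by a smooth cutoff, we may assume that $u(a)=0$ when $B(a,3)$ contains too many points. Then $U=(u(a))_{a\in\omega\cap B(0,1)}$ is a bounded vector.

Let $\cF_R$ be generated by $\omega\cap B(0,R)$, and put $U_R=\bE[U|\cF_R]$. Integrating by parts against $\cF_R$-measurable fields gives, for $|b|<R$,
\begin{equation}\label{cov}
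\nabla_bU_R=\bE[\nabla_bU\,|\,\cF_R]+\Cov(U,F(b)\,|\,\cF_R).
\end{equation}
Let $\phi_L$ be a smooth probability density on $[L,2L]$ with $\phi_L\le C/L$. We claim that
\begin{equation}\label{covb}
\bE\sum_b\Big|\int_{R>|b|}\phi_L(R)\Cov(U,F(b)\,|\,\cF_R)\,dR\Big|^2\le C\qquad\text{uniformly in }L .
\end{equation}

For dyadic $t$ with $2\le t\le2L$, let $\mathcal A_t=\{b:t\le R-|b|<2t\}$ and $F_t=-2\cE_t$. Let also $\mathcal A_1=\{b:0<R-|b|<2\}$ and $F_1=F$. Each $\mathcal A_t$ has area at most $CLt$. Put $r=\sqrt{tL}$. By \eqref{force}, for $b\in\mathcal A_t$ the difference $F(b)-F_t(b)$ is $\cF_R$-measurable, and $F(b)+2\cE_r(b)$ is $\cF_{R+r}$-measurable. Therefore
\[
\Cov(U,F(b)\,|\,\cF_R)=\bE[(U_{R+r}-U_R)F_t(b)\,|\,\cF_R]-2\,\bE[(U-U_{R+r})\cE_r(b)\,|\,\cF_R].
\]
Let $\Delta_R=|U_{R+r}-U_R|$, which is bounded. By the Cauchy--Schwarz inequality,
\[
\bE\sum_{b\in\mathcal A_t}\Delta_R^6\le CLt\,(\bE\Delta_R^2)^{1/2}.
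\]
H\"older's inequality and \eqref{mom} then give
\[
\bE\sum_{b\in\mathcal A_t}|\Cov(U,F(b)\,|\,\cF_R)|^2\le CLt\,\big[t^{-2}(\bE\Delta_R^2)^{1/6}+r^{-2}\big].
\]
Since $U_R$ is a bounded martingale, $\int\phi_L(R)\,\bE\Delta_R^2\,dR\le Cr/L$. For a fixed $b$, the radii with $b\in\mathcal A_t$ have $\phi_L$-measure at most $Ct/L$. So the part of the integral in \eqref{covb} coming from $\mathcal A_t$ has squared norm at most
\[
C\,\frac tL\,Lt\,\big[t^{-2}(r/L)^{1/6}+r^{-2}\big]\le C(t/L)^{1/12}.
\]
Summing the norms over dyadic $t$ proves \eqref{covb}.

The density of $n$ points in $B(0,R)$ is the squared Vandermonde determinant times a function that is bounded above and below. The diagonals have capacity zero. So $(R,\omega)\mapsto U_R$ can be approximated in $L^2(\phi_L\,dR;H^1)$ by uniformly bounded functions $\tilde U_R$ that vanish for large $n$ and are smooth in $R$ and in the points, up to the boundary.

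The function $\bar U_L=\int\phi_L(R)\tilde U_R\,dR$ is local and Lipschitz. Its gradient in $b$ is the $\phi_L$-average of $\nabla_b\tilde U_R$, plus a term of size $O(1/L)$ from the jump of $\tilde U_R$ at $R=|b|$. Only $O(L^2)$ points contribute on average. By \eqref{cov} and \eqref{covb}, $\bE|\nabla\bar U_L|^2$ stays bounded. Also $\bar U_L\to U$ in $L^2$.

Finally, $\int\iota(a-z)\bar U_L(a-z;\omega-z)\,dz$ is covariant, has bounded energy, and converges to $u$. A cutoff in the number of points and a mollification of their positions turn it into an element of $\sD$.
\end{proof}

\subsection{Closed Forms}
A \emph{cocycle} is an almost surely finite covariant function of pairs that satisfies $\kappa(a,b)+\kappa(b,b')=\kappa(a,b')$. Suppose that $\kappa$ is square integrable on each set of regular pairs. Fix a large mesh $\ell$. For a coordinate vector $e$, the variable $\kappa(p((\ell e)^*),p(0^*))$ is a sum along a path $\Gamma$. It is integrable, by stationarity and $\bE W^2<\infty$. Define the \emph{slope} $m\in\R^2$ by
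\begin{equation}\label{slope}
\ell\,m\cdot e=\bE\,\kappa\big(p((\ell e)^*),p(0^*)\big).
\end{equation}
As with $\mathbf e$, we write $\mathbf m_b(a)=m\one_{b=a}$.

\begin{prop}\label{closed}
If such a cocycle has weak gradient $\eta(a)-\eta(b)$ for some $\eta\in\sH$, then $\eta-\mathbf m\in\sG$.
\end{prop}
\begin{proof}
Put $\kappa'(a,b)=\kappa(a,b)-m\cdot(a-b)$ and $\eta'=\eta-\mathbf m$. We first show that $\kappa'$ is sublinear, as one does for correctors on percolation clusters \cite{BB}. The Ginibre process is mixing. The mean ergodic theorem along the two axes gives
\[
\bE|\kappa(p(z^*),p(0^*))-m\cdot z|=o(|z|).
\]
By stationarity, the variables $\max_b|\kappa(b,p(z^*))|$, with $b$ ranging over the cell of $z$, form a tight family. Hence
\begin{equation}\label{sub}
L^{-2}\sum_{|b|\le L}\min\{|\kappa'(0,b)|/L,\,1\}\longrightarrow0\qquad\text{in }\bP^0\text{-probability}.
\end{equation}

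Let $\zeta$ be smooth, equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. Put
\[
w(a,b)=\iota_L(b-a)\,\zeta\Big(\sum_{b'}\iota_{4L}(b'-a)\Big).
\]
The row and column sums of $w$ are bounded, and $\sum_bw(0,b)\to1$ in probability. Let $[\cdot]_L$ denote truncation to $[-L,L]$, and let $u_L(a)=\sum_bw(a,b)[\kappa'(a,b)]_L$. This function is bounded and covariant. With $w'(b)=w(0,b)\one_{|\kappa'(0,b)|<L}$, its weak gradient is
\[
\nabla u_L(0)=\sum_bw'(b)\,\eta'(0)-\sum_bw'(b)\,\eta'(b)+\sum_b[\kappa'(0,b)]_L\nabla w(0,b).
\]
The first sum tends to $\eta'$ in $\sH$, by \eqref{sub}.

The second sum is linear in $\eta'$. Its norm is at most $C\|\eta'\|$, by the Cauchy--Schwarz inequality and the bounds on the row and column sums. For a bounded field of finite range its norm is $O(1/L)$. So it tends to $0$.

In the third sum, each of the $O(L^2)$ components other than the one at the origin is $O(L^{-2})$. The component at the origin is bounded, and it is at most a constant times the expression in \eqref{sub}. So this sum also tends to $0$.

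Thus $\nabla u_L\to\eta'$ in $\sH$, and Proposition \ref{HW} completes the proof.
\end{proof}

\section{Diffusion of Colors}

\subsection{Main Estimate}
Fix $\delta>0$. Choose $\chi\in\sD^2$ such that the fields $\Phi^e=\mathbf e+\nabla(e\cdot\chi)$ satisfy $\|\Phi^e-\eta^e\|\le\delta|e|$. For each $\eps$ and $N$ choose some $f\in\sP_K$. Let $\Lim$ be an iterated limit along ultrafilters, first as $N\to\infty$ and then as $\eps\to0$. Every iterated $\limsup$ is realized by such a limit.

\begin{prop}\label{key}
For $\psi\in C^\infty(\T)$ and $|e|=1$,
\[
\Big|\Lim E_f\Big[\frac1{\sqrt N}\sum_a\psi(\tilde a)\,\hat s_a\,\Phi^e(a)\cdot\nabla\log f+\frac SN\sum_as_a\,\partial_e\psi(\tilde a)\Big]\Big|\le C\delta\|\psi\|_\infty\big(\Lim I(f)\big)^{1/2}.
\]
\end{prop}
\begin{proof}
\emph{Step 1: the limiting gradient.} Consider covariant fields $\Phi$ of finite range, with entries in $\mathcal Q$ and with boundedly many nonzero entries in each row and column. They are dense in $\sH$ and include $\Phi^e$. Put
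\[
\mathsf H(\Phi)=\Lim\frac1{\sqrt N}E_f\sum_a\psi(\tilde a)\,\hat s_a\,\Phi(a)\cdot\nabla\log f .
\]
Apply the Cauchy--Schwarz inequality and expand $|\sum_a\psi(\tilde a)\hat s_a\Phi(a)|^2$. The off-diagonal terms vanish by Lemma \ref{color}(b), and Lemma \ref{loceq} controls the diagonal ones. Hence $\mathsf H(\Phi)=\langle\eta,\Phi\rangle$ for some $\eta\in\sH$ with
\[
\|\eta\|\le C\|\psi\|_\infty(\Lim I(f))^{1/2}.
\]

\emph{Step 2: the limiting cocycle.} For $g(a,b)$ in $\mathcal Q$ supported on regular pairs, put
\[
\mathsf K(g)=\Lim\frac1{\sqrt N}E_f\sum_{a,b}\psi(\tilde a)(s_a-s_b)g(a,b).
\]
By \eqref{swapb} and Lemma \ref{loceq}, $\mathsf K(g)=\bE^0\sum_b\kappa(0,b)g(0,b)$, where $\kappa$ is square integrable on each set of regular pairs. Almost surely, every pair is regular for some $(R,\Lambda)$. By \eqref{swapb} again, evaluating $\psi$ at another point within bounded distance does not change $\mathsf K$. Testing the identity $(s_a-s_b)+(s_b-s_{b'})=s_a-s_{b'}$ against functions of triples therefore shows that $\kappa$ is a cocycle.

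Let $\Phi(a,b)$ be a test field with two marked points, and let $\Phi^z$ be its translate by $z$. On the torus, consider the vector field
\[
\mathbf V=\int\psi(\tilde z)\sum_{a,b}(s_a-s_b)\Phi^z(a,b)\,dz .
\]
Moving the inside points does not change the field created by the outside points. So the exact identity $E_f[\mathbf V\cdot\nabla\log f]=-E_f\dv_\mu\mathbf V$ involves no derivative of $g^0$. The function $\dv_\mu\Phi$ is bounded and supported on regular pairs. Also $s_a-s_b=\hat s_a-\hat s_b+O_\eps(N^{-1/2})$. Dividing by $\sqrt N$ and applying $\Lim$ gives
\[
\bE\sum_{a,b}(\eta(a)-\eta(b))\cdot\Phi(a,b)=-\bE\sum_{a,b}\kappa(a,b)\dv_\mu\Phi(a,b).
\]
By Proposition \ref{closed}, $\eta-\mathbf m\in\sG$, where $m$ is the slope of $\kappa$.

\emph{Step 3: the slope.} Place the grid uniformly at random, and let $e'$ be a coordinate vector. On $\Omega_N$, summation by parts gives
\begin{equation}\label{sbp}
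\frac1{\sqrt N}\sum_z\psi(\tilde z)\big(s_{p((z+\ell e')^*)}-s_{p(z^*)}\big)=-\frac\ell N\sum_z\partial_{e'}\psi(\tilde z)\,s_{p(z^*)}+o(1).
\end{equation}
We multiply by $\one_{\Omega_N}$ and apply $\Lim E_f$. By Lemma \ref{color}(a) and \eqref{clu}, the right side becomes $-\ell^{-1}\Lim E_f\int\theta^\eps\partial_{e'}\psi$.

On the left side, write each difference as a sum along its path $\Gamma$. Replace the paths by those constructed from the clusters of size at most $D$ only, deleting the edges with a bad endpoint. The two constructions agree except near the larger filled clusters. By \eqref{swapb} and \eqref{clu}, the error tends to $0$ as $D\to\infty$. After averaging over the position of the grid, the truncated sum has the form $\mathsf K(g_D)$ with $g_D\in\mathcal Q$. The same truncation estimate under $\bP$ and \eqref{slope} give $\mathsf K(g_D)\to\ell^{-1}m\cdot e'$. Therefore
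\[
m=-\Lim E_f\int\theta^\eps\,\nabla\psi=-\Lim\frac1NE_f\sum_as_a\nabla\psi(\tilde a).
\]

Since $\eta^e\perp\sG$, we have $\langle\eta,\eta^e\rangle=\langle\mathbf m,\eta^e\rangle=S\,m\cdot e$. Thus $|\mathsf H(\Phi^e)-S\,m\cdot e|\le\delta\|\eta\|$, which is the claim.
\end{proof}

\subsection{Proof of the Replacement Lemma}
We return to macroscopic units. The Fisher information of $f$ is now $NI(f)$, and $\dv_\mu$ denotes the divergence on $\T^N$ with respect to $\mu_N$.

Fix a time and a control $h$. Let $\bar h=\sum_c\theta_c^\eps h_c$. Decompose it as $\bar h=v+\nabla\phi$, with $v=\mathsf P\bar h$ and $\int\phi=0$. Put $a_i=\sqrt Nx_i$ and
\[
\hat h_i=h_{\sigma_i}(x_i)-\bar h(x_i)=\sum_c\hat s^{\,c}_{a_i}h_c(x_i),
\]
where $s^c$ is the indicator of color $c$. Define
\[
\Xi=\frac1{\sqrt N}\sum_i\hat h_i\cdot\chi(a_i)-\sum_i\phi(x_i),\qquad b_j[h]=h_{\sigma_j}(x_j)+\nabla_j\Xi .
\]
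The first term of $\Xi$ is the corrector for self-diffusion, and the second is a pressure.

Let $\varrho_N$ be the $H^{-2}$ distance between $\frac1N\sum\delta_{x_i}$ and Lebesgue measure. The derivatives of $\theta^\eps_c$ with respect to one particle are $O_\eps(1/N)$, and $\phi$ has mean zero. Hence
\begin{equation}\label{b}
b_j[h]=v(x_j)+\sum_i\Phi^{\hat h_i}_{a_j}(a_i)+r_j,\qquad |r_j|+\frac{|\Xi|}N\le C_{\eps,\chi,h}\big(N^{-1/2}+\varrho_N\big).
\end{equation}
In particular $|b|^2\le C_{\eps,\chi,h}N$. Moreover $\limsup_N\sup_{\sP_K}\frac1NE_f|b|^2\le C_{\chi,h}$, with a constant independent of $\eps$ and $K$.

\subsubsection{Static estimates}
We claim that
\begin{align}
&\Lim E_f\Big|\frac1N\,b[h]\cdot b[h']-q_{\theta^\eps}(h,h')\Big|\le C_{h,h'}\,\delta,\label{s1}\\
&\Big|\Lim\frac1NE_f\Big[\dv_\mu b[h]-S\sum_i\dv h_{\sigma_i}(x_i)\Big]\Big|\le C_h\,\delta\,\big(\Lim I(f)\big)^{1/2}.\label{s2}
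\end{align}

For \eqref{s1}, insert \eqref{b}. The product of the first terms gives $\int v\cdot v'$. The mixed products vanish by Lemma \ref{color}(a), since $v$ is bounded in $L^2$. In the product of the two sums, the terms with different indices vanish by Lemma \ref{color}(b). In the diagonal terms, Lemma \ref{color}(a) replaces the indicator of color $c$ by $\theta^\eps_c$. Lemma \ref{loceq} then gives
\[
\int\sum_c\theta_c^\eps\,\big\langle\Phi^{h_c-\bar h},\Phi^{h'_c-\bar h'}\big\rangle\,dx=S\int\Big(\sum_c\theta^\eps_c\,h_c\cdot h_c'-\bar h\cdot\bar h'\Big)dx+O(\delta)+o(1).
\]

For \eqref{s2}, write $E_f\dv_\mu b=-E_f[b\cdot\nabla\log f]$ and insert \eqref{b}. The remainder $r$ contributes $o(N)$, by the Cauchy--Schwarz inequality. Integrating by parts again, the term $v$ contributes $E_fA_v+O_\eps(1)$. The field $v$ is random, but for fixed $\eps$ it ranges over a bounded subset of $C^\infty$. Expanding it in a Fourier series and applying Lemma \ref{stress} gives $E_f|A_v|=o(N)$. For the middle term of \eqref{b}, apply Proposition \ref{key} to each color and each component of $h_c$.

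\subsubsection{Dynamic estimates}
There are only $m^N$ colorings. By this and Assumption 1, it suffices to prove the estimates in equilibrium, uniformly over deterministic colorings. The Feynman--Kac formula gives
\begin{equation}\label{FK}
\frac1N\log\mathbb E^{\mu_N}\exp\Big\{\lambda N\int_{t_1}^{t_2}V_t(X(t))\,dt\Big\}\le\int_{t_1}^{t_2}\sup_f\Big\{\lambda E_fV_t-\frac18I(f)\Big\}dt .
\end{equation}
Our observables are invariant under permutations of particles of the same color. By convexity of $I$, the supremum may be taken over densities of the colored configuration.

Take for $V_t$ the quantity inside the expectation in \eqref{s1}, or $\pm\frac1N$ times the bracket in \eqref{s2}. The bounds on $|b|^2$ show that for large $N$ the supremum may be restricted to $\sP_K$, where $K$ does not depend on $\eps$. After $N\to\infty$ and $\eps\to0$, the supremum is therefore at most $C(\lambda\delta+\lambda^2\delta^2)$. For \eqref{s1} the constants are dominated by multiples of $\|h(t)\|_{C^k}\|h'(t)\|_{C^k}$, so Fatou's lemma applies in \eqref{FK}. We use \eqref{s2} only for smooth $h=\nabla g$.

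By Chebyshev's inequality, for any $\gamma,\lambda>0$ we can thus choose $\delta$, and then $\eps$, so that the time integral of $V_t$ exceeds $\gamma$ with probability at most $e^{-\lambda N}$ for large $N$. By Lemma \ref{color}(c), the same holds for $V_t=|q_{\theta^\eps}(h,h')-q_{\theta^{\eps'}}(h,h')|$ when both $\eps$ and $\eps'$ are small.

Lemma \ref{expm}, applied to $\xi(a)=cN\psi(\tilde a)$, gives
\begin{equation}\label{unif}
\mu_N(\varrho_N>\gamma)\le Ce^{-c_\gamma N^2}.
\end{equation}
By \eqref{b}, the values of $\Xi/N$ at $t_1$ and $t_2$ are super-exponentially negligible. So is the time integral of $\partial_t\Xi/N$, which obeys the same bound.

If $h=\nabla g$, then $b[h]$ is the gradient of $U=\sum_ig_{\sigma_i}(t,x_i)+\Xi$. It\^o's formula reads
\[
dU=\big(\partial_tU+\tfrac12\dv_\mu b\big)dt+b\cdot dB .
\]
Replacing $\dv_\mu b$ by $S\sum_i\Delta g_{\sigma_i}$ turns $\frac1N\int b\cdot dB$ into $\mathsf L_N(g)$.

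Finally, let $\delta$ and the parameter $\eps$ in the definition of $b$ tend to zero with $N$, slowly enough for all members of the countable family. This diagonal choice gives \eqref{r1} and \eqref{r2}.\qed

\section{Empirical Process}

\subsection{Exponential Tightness}
In equilibrium, the time-reversed process solves \eqref{sde} with other Brownian motions $\hat B_i$. As in \cite{LZ}, the lifted paths satisfy
\[
2\,(X_i(t)-X_i(s))=(B_i(t)-B_i(s))-(\hat B_i(T-s)-\hat B_i(T-t)).
\]
Let $[\cdot]$ be the H\"older seminorm of order $1/4$. The Cauchy--Schwarz inequality gives $\mathbb E^{\mu_N}\exp\sum_i[X_i]\le e^{CN}$. The sets $\{Q:E^Q[X]\le L\}$ are compact. By Assumption 1, $R_N$ is therefore exponentially tight.

It remains to prove, for every $Q$, that
\begin{equation}\label{local}
\inf_{O\ni Q}\limsup_{N\to\infty}\frac1N\log\PN[R_N\in O]\le-\sI(Q)\le\inf_{O\ni Q}\liminf_{N\to\infty}\frac1N\log\PN[R_N\in O],
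\end{equation}
where $O$ ranges over open sets. Together with exponential tightness, \eqref{local} gives the LDP and shows that $\sI$ is a good rate function \cite[Theorem 4.1.11 and Lemma 1.2.18]{DZ}.

\subsection{Upper Bound}
If $Q$ is not incompressible, the left side of \eqref{local} is $-\infty$ by \eqref{unif}. So let $Q$ be incompressible.

Put $t_k=k2^{-n}T$, and divide $\T$ into squares of side $2^{-n}$. On $[t_k,t_{k+1}]$, let the color of a path be the list of squares that it occupies at times $t_0,\dots,t_k$. Choose a smooth function $g_c(t,x)$ for each interval and each color. As $n$ varies, these families $g$ form a vector space. Each of them defines a predictable process $\nabla g=\nabla g_c(t,X_t)$.

Let $\mathsf L_Q(g)$ be the sum, over the intervals, of the expression $\mathsf L_N(g)$ with $R_N$ replaced by $Q$. This functional is continuous at $Q$, because the boundaries of the squares are null sets. For a predictable process $h$, put $\bar h(t,x)=E^Q[h_t\,|\,X_t=x]$ and
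\[
q_Q(h)=\int_0^T\Big(S\,E^Q|h_t-\bar h(t,X_t)|^2+\int_\T|\mathsf P\bar h|^2dx\Big)dt\le E^Q\int_0^T|h_t|^2dt .
\]
For $h=\nabla g$ this is $\int q_\theta(h,h)\,dt$, where $\theta$ denotes the densities of the colors under $Q$.

Let $M=\int_0^Tb[\nabla g]\cdot dB$, with $b$ given on each interval by Theorem \ref{repl}. Then $\exp\{M-\frac12\langle M\rangle\}$ has mean one. Fix $\gamma>0$, then take $\eps$ and the neighborhood $O$ small. On $\{R_N\in O\}$, outside an event of arbitrarily large exponential cost,
\[
\tfrac1N\big(M-\tfrac12\langle M\rangle\big)\ge\mathsf L_Q(g)-\tfrac12q_Q(\nabla g)-\gamma .
\]
So the left side of \eqref{local} is at most $-\sup_g\{\mathsf L_Q(g)-\frac12q_Q(\nabla g)\}$. The next lemma completes the upper bound.

\begin{lem}
For incompressible $Q$, we have $\sup_g\{\mathsf L_Q(g)-\frac12q_Q(\nabla g)\}=\sI(Q)$.
\end{lem}
\begin{proof}
The processes $\nabla g$ are dense in the space of square integrable predictable processes. Indeed, consider $e\one_A\one_{(s,t]}$, where $s$ and $t$ are grid times and $A$ is determined by the color at time $s$. On a fine grid, take $g$ with bounded gradient, equal to $e\one_A$ on a fixed ball around the last recorded square for times in $(s,t]$, and zero at other times. Then $\nabla g$ approximates the given process, by continuity of the paths.

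If the supremum is finite, then $|\mathsf L_Q(g)|\le C\|\nabla g\|_{L^2(Q\otimes dt)}$. So $\mathsf L_Q(g)=E^Q\int\beta\cdot\nabla g\,dt$ for a predictable $\beta\in L^2$. This says that $Q$ solves the martingale problem for $\frac S2\Delta+\beta\cdot\nabla$, and so $\sI(Q)<\infty$. Conversely, if $\sI(Q)<\infty$, then $\mathsf L_Q$ has this form by It\^o's formula.

In either case the supremum equals $\sup_h\{E^Q\int\beta\cdot h\,dt-\frac12q_Q(h)\}$ over all predictable $h\in L^2$. Optimize separately over $\bar h$ and $h-\bar h$, using $v=\mathsf Pv$. The result is \eqref{rate}.
\end{proof}

\subsection{Lower Bound}
Let $\sI(Q)<\infty$, and let $O$ be a neighborhood of $Q$. Choose a compact set $\mathscr K$ with $\PN[R_N\notin\mathscr K]\le e^{-N(\sI(Q)+1)}$ for large $N$.

Let $O_n$ be the set of measures that can be coupled with $Q$ so that, with probability at least $1-2^{-n}$, the two paths are within $3\cdot2^{-n}$ of each other at all times $t_k<T$. By compactness, $O_n\cap\mathscr K\subset O$ for large $n$. Fix such an $n$. It suffices to prove
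\begin{equation}\label{goal}
\liminf_{N\to\infty}\frac1N\log\PN[R_N\in O_n]\ge-\sI(Q).
\end{equation}

\subsubsection{Approximation}
Use the colors of Section 5.2, discarding those of $Q$-probability zero. Let $\mathsf p$ be the heat kernel on $\T$ at a small time. On each interval put
\[
\theta_c(t,x)=E^Q[\one_c\,\mathsf p(x-X_t)],\qquad j_c(t,x)=E^Q[\one_c\,\beta_t\,\mathsf p(x-X_t)].
\]
These functions are smooth in $x$, and each $\theta_c$ is bounded below. They satisfy
\[
\partial_t\theta_c+\dv j_c=\tfrac S2\Delta\theta_c,\qquad\sum_c\theta_c=1,\qquad\sum_cj_c=v_{\mathsf p}:=v*\mathsf p .
\]
Define the control $h_c=v_{\mathsf p}+(j_c/\theta_c-v_{\mathsf p})/S$. Then $\bar h=v_{\mathsf p}$ is divergence free, so $\theta$ solves
\begin{equation}\label{pde}
\partial_t\theta_c=\tfrac S2\Delta\theta_c-\dv\big[\theta_c\,(Sh_c-S\bar h+\mathsf P\bar h)\big],\qquad\bar h=\sum_c\theta_ch_c .
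\end{equation}
By Jensen's inequality,
\begin{equation}\label{cost}
\frac12\int_0^Tq_\theta(h,h)\,dt=\int_0^T\!\!\int_\T\Big[\frac1{2S}\sum_c\frac{|j_c|^2}{\theta_c}-\frac{1-S}{2S}|v_{\mathsf p}|^2\Big]dx\,dt\le\sI(Q)+o(1)
\end{equation}
as $\mathsf p$ approaches $\delta_0$.

\subsubsection{Uniqueness}
Let $\theta'$ be another weak solution of \eqref{pde} on one of the intervals, with values in $[0,1]$ and the same initial data. The difference $w=\theta'-\theta$ solves $\partial_tw_c=\frac S2\Delta w_c-\dv J_c$, where
\[
J_c=w_c\,\frac{j_c}{\theta_c}+\theta'_c\,(\mathsf P-S)\sum_{c'}w_{c'}h_{c'} .
\]
Thus $\|J(t)\|_2\le C\|h(t)\|_\infty\|w(t)\|_2$. The energy estimate $\|w(t)\|_2^2\le C\int^t\|J\|_2^2$ and Gronwall's lemma give $w=0$.

\subsubsection{Perturbed process}
We color the particles at random. At time $0$, a particle at $x$ receives color $c$ with probability $\theta_c(0,x)$. At time $t_k$, a particle of color $c$ at $x$ receives the color $c'$ extending $c$ with probability $\theta_{c'}(t_k,x)/\theta_c(t_k,x)$. These choices are conditionally independent.

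Apply Theorem \ref{repl} on each interval to $h$ and to a countable dense family of gradients, and let $M=\int b[h]\cdot dB$. By \eqref{r2} and \eqref{unif}, there is a constant $C_0$ such that $\langle M\rangle_T<C_0N$ outside a super-exponentially small event. Stop $M$ when $\langle M\rangle$ reaches $C_0N$, and put
\[
d\tilde{\mathbb P}_N=\exp\{M-\tfrac12\langle M\rangle\}\,d\PN .
\]
The second moment of this density is at most $e^{C_0N}$. So all our super-exponential estimates remain valid under $\tilde{\mathbb P}_N$.

Under $\tilde{\mathbb P}_N$, Girsanov's theorem gives, in probability,
\[
\frac1N\int b[\nabla g]\cdot dB=\frac1N\int b[\nabla g]\cdot b[h]\,dt+o(1).
\]
By Theorem \ref{repl}, $\mathsf L_N(g)-\int q_{\theta^\eps}(\nabla g,h)\,dt\to0$ in probability as $N\to\infty$ and then $\eps\to0$. On each interval the empirical densities of colors are tight, by Section 5.1. Their limit points sum to $1$ by \eqref{unif}, and they solve \eqref{pde}. We apply the law of large numbers at each recoloring and uniqueness on each interval. By induction on $k$, the densities of colors converge to $\theta$.

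In particular, the empirical law of the final list of squares converges to its law under $Q$. The fraction of particles that are farther than $2^{-n}$ from their recorded square at time $t_k$ is asymptotically at most $\int_{|x|\ge2^{-n}}\mathsf p$. If $\mathsf p$ is concentrated enough, it follows that $\tilde{\mathbb P}_N[R_N\in O_n]\to1$.

By Girsanov's theorem and \eqref{r2},
\[
\frac1N\log\frac{d\tilde{\mathbb P}_N}{d\PN}\longrightarrow\frac12\int_0^Tq_\theta(h,h)\,dt\qquad\text{in }\tilde{\mathbb P}_N\text{-probability}.
\]
Together with \eqref{cost}, this proves \eqref{goal}. With Proposition \ref{bounds}, the proof of Theorem \ref{main} is complete.\qed

\begin{thebibliography}{99}\small
\bibitem{ACLZ} M. Arnaudon, A. B. Cruzeiro, C. L\'eonard, J.-C. Zambrini, An entropic interpolation problem for incompressible viscous fluids, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 56 (2020).
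\bibitem{BPS} N. Benedikter, M. Porta, B. Schlein, Mean-field evolution of fermionic systems, \emph{Comm. Math. Phys.} 331 (2014).
\bibitem{BB} N. Berger, M. Biskup, Quenched invariance principle for simple random walk on percolation clusters, \emph{Probab. Theory Related Fields} 137 (2007).
\bibitem{Be} R. J. Berman, Sharp deviation inequalities for the 2D Coulomb gas and K\"ahler geometry, I, preprint (2019).
\bibitem{BL} J. Boursier, T. Lebl\'e, Existence of a fluid phase for the two-dimensional one-component plasma, arXiv:2611.17174.
\bibitem{BQ} A. I. Bufetov, Y. Qiu, Conditional measures of generalized Ginibre point processes, \emph{J. Funct. Anal.} 272 (2017).
\bibitem{Ch} D. Chafa\"i, An optimal Poincar\'e inequality for the complex Ginibre log-gas, arXiv:2608.19358.
\bibitem{DZ} A. Dembo, O. Zeitouni, \emph{Large Deviations Techniques and Applications}, 2nd ed., Springer, 1998.
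\bibitem{Fol} H. F\"ollmer, Random fields and diffusion processes, in \emph{Lecture Notes in Math.} 1362, Springer, 1988.
\bibitem{Fo} P. J. Forrester, Particles in a magnetic field and plasma analogies: doubly periodic boundary conditions, arXiv:math-ph/0512041.
\bibitem{G} I. Grigorescu, Self-diffusion for Brownian motions with local interaction, \emph{Ann. Probab.} 27 (1999).
\bibitem{GP} M. Z. Guo, G. C. Papanicolaou, Self-diffusion of interacting Brownian particles, in \emph{Probabilistic Methods in Mathematical Physics}, Academic Press, 1987.
\bibitem{HHMT} J. Hoeksema, T. Holding, M. Maurelli, O. Tse, Large deviations for singularly interacting diffusions, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 60 (2024).
\bibitem{H} L. H\"ormander, $L^2$ estimates and existence theorems for the $\bar\partial$ operator, \emph{Acta Math.} 113 (1965).
\bibitem{KOT} Y. Kawamoto, H. Osada, H. Tanemura, Uniqueness of Dirichlet forms related to infinite systems of interacting Brownian motions, \emph{Potential Anal.} 55 (2021).
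\bibitem{KV} C. Kipnis, S. R. S. Varadhan, Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions, \emph{Comm. Math. Phys.} 104 (1986).
\bibitem{LZ} T. J. Lyons, W. A. Zheng, A crossing estimate for the canonical process on a Dirichlet space and a tightness result, \emph{Ast\'erisque} 157--158 (1988).
\bibitem{O1} H. Osada, An invariance principle for Markov processes and Brownian particles with singular interaction, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 34 (1998).
\bibitem{O2} H. Osada, Infinite-dimensional stochastic differential equations related to random matrices, \emph{Probab. Theory Related Fields} 153 (2012).
\bibitem{O3} H. Osada, Ginibre interacting Brownian motion in infinite dimensions is sub-diffusive, arXiv:2109.14833.
\bibitem{PP} R. Pemantle, Y. Peres, Concentration of Lipschitz functionals of determinantal and other strong Rayleigh measures, \emph{Combin. Probab. Comput.} 23 (2014).
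\bibitem{Q} J. Quastel, Diffusion of color in the simple exclusion process, \emph{Comm. Pure Appl. Math.} 45 (1992).
\bibitem{QRV} J. Quastel, F. Rezakhanlou, S. R. S. Varadhan, Large deviations for the symmetric simple exclusion process in dimensions $d\ge3$, \emph{Probab. Theory Related Fields} 113 (1999).
\bibitem{R} F. Rezakhanlou, Propagation of chaos for symmetric simple exclusions, \emph{Comm. Pure Appl. Math.} 47 (1994).
\bibitem{S} I. Seo, Large-deviation principle for interacting Brownian motions, \emph{Comm. Pure Appl. Math.} 70 (2017).
\bibitem{Su} K. Suzuki, Spectral gap for unlabelled Ginibre interacting Brownian motion, arXiv:2608.17437.
\bibitem{T} \'A. Tim\'ar, Boundary-connectivity via graph theory, \emph{Proc. Amer. Math. Soc.} 141 (2013).
\bibitem{V} S. R. S. Varadhan, Nonlinear diffusion limit for a system with nearest neighbor interactions II, in \emph{Asymptotic Problems in Probability Theory}, Pitman Res. Notes Math. 283, 1993.
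\end{thebibliography}

\end{document}
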